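\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ov}{\overline}

\title{\bf Weak solutions to three-dimensional stationary isothermal Navier--Stokes equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stationary compressible Navier--Stokes equations with the no-slip condition have a renormalized weak solution in every bounded three-dimensional Lipschitz domain and for every heat ratio $\gamma\ge1$, including the isothermal end point $\gamma=1$. The mass and the external force $\rho f+g$ are arbitrary, and no symmetry is assumed. We also construct isothermal flows in $\R^3$ with prescribed density at infinity, and non-trivial flows in $\R^2\times\mathbb T$. The main new tools are a doubling inequality for the pressure and a superharmonic boundary truncation adapted to the velocity.
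\end{abstract}

\section{Introduction and main results}

Let $\X$ be $\R^3$ or $\R^2\times\mathbb T$, where $\mathbb T=\R/\mathbb Z$. In a domain $\Omega\subset\X$ we study the system
\begin{equation}\label{NS}
\begin{cases}
\dv(\rho u)=0,\\
\dv(\rho u\otimes u)-\mu\Delta u-\lambda\nabla\dv u+\nabla P=\rho f+g,
\end{cases}
\end{equation}
for a density $\rho\ge0$ and a velocity $u$. The pressure and the viscosities satisfy
\[
P=a\rho^\gamma,\qquad a>0,\quad\gamma\ge1,\qquad \mu>0,\quad\mu+\lambda>0.
\]
After rescaling $u$ we take $a=1$. For the forces we assume
\begin{equation}\label{force}
f\in L^\infty(\Omega),\qquad g=\dv G,\quad G\in L^2(\Omega).
\end{equation}
When $\Omega$ is bounded, this allows every $g\in H^{-1}(\Omega)$, and we prescribe
\begin{equation}\label{bc}
u|_{\partial\Omega}=0,\qquad\int_\Omega\rho\,dx=M>0 .
\end{equation}
Our main concern is the isothermal case $\gamma=1$.

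The large data theory of \eqref{NS} began with Lions \cite{L}, who treated $\gamma>5/3$ in three dimensions. Novo--Novotn\'y reached $\gamma>3/2$ for potential $f$ \cite{NN1}, and extended the theory in these ranges to Lipschitz domains \cite{NN2}. Potential estimates for the pressure, due to Frehse--Goj--Steinhauer \cite{FGS} and Plotnikov--Soko\l owski \cite{PS}, led to smaller exponents \cite{BN,FSW3}. The range $\gamma>1$ was then covered by Jiang--Zhou \cite{JZ} for periodic flows, by Jessl\'e--Novotn\'y \cite{JN} for slip conditions, and by Plotnikov--Weigant \cite{PW} for the no-slip condition in $C^2$ domains.

For $\gamma=1$, the planar Dirichlet problem was solved by Frehse--Steinhauer--Weigant \cite{FSW2}. In three dimensions the potential estimates do not exclude concentration of the kinetic energy, see \cite{PS}. Fan--Jiang \cite{FJ} obtained axisymmetric solutions without swirl in $\mathbb D\times\mathbb T$, with $\mathbb D$ the unit disc, and in $\R^2\times\mathbb T$. They assume that $f=0$ and that $g$ has zero mean on every axial circle. To our knowledge, the general three-dimensional problem has remained open.

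There has been recent progress on the evolution problem. In three dimensions, Hong--Peng--Zhu \cite{HPZ} treat $\gamma>4/3$ and Liu--Zhang \cite{LZ} treat $\gamma>9/8$. In two dimensions, Yu \cite{Yu} constructs renormalized solutions for $\gamma=1$. We use ideas from \cite{HPZ} and \cite{Yu}, as explained below, and prove the versions that we need.

We write $\mathbb S(u)=\mu\nabla u+\lambda(\dv u)I$, $\|\cdot\|_q$ for the $L^q$ norm, $\fint$ for the mean value, and $B_r$ for a ball of radius $r$. The volume element is usually omitted.

\begin{definition}
A pair $(\rho\ge0,u)$ is a weak solution to \eqref{NS} in $\Omega$ if $P,\rho|u|^2\in L^1_{loc}(\Omega)$, $\nabla u\in L^2(\Omega)$, and \eqref{NS} holds in $\mathcal D'(\Omega)$. It is renormalized if, after extension of $\rho$ and $u$ by zero,
\begin{equation}\label{ren}
\dv(b(\rho)u)+\big(\rho b'(\rho)-b(\rho)\big)\dv u=0\quad\text{in }\mathcal D'(\X)
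\end{equation}
for $b(s)=s$ and for all $b\in C^1([0,\infty))$ such that $b'$ has compact support.
\end{definition}

Our solutions in bounded domains also satisfy the energy inequality
\begin{equation}\label{en}
\int_\Omega\mathbb S(u):\nabla u\le\int_\Omega\big(\rho f\cdot u-G:\nabla u\big),
\end{equation}
whose left side is at least $\min\{\mu,\mu+\lambda\}\|\nabla u\|_2^2$. They are limits of solutions with the artificial pressure
\[
P_\delta(\rho)=\rho^\gamma+\delta(\rho^2+\rho^\alpha),\qquad\alpha=\gamma+6,\quad0<\delta\le1 .
\]
The next lemma belongs to the classical theory \cite{L,NS}. We include a proof in Subsection \ref{S41} to cover our domains and normalizations.

\begin{lemma}\label{Lapp}
Assume \eqref{force} and let $M>0$.

(a) If $\Omega\subset\X$ is a bounded Lipschitz domain, then \eqref{NS} with $P=P_\delta(\rho)$ has a renormalized weak solution $(\rho,u)\in L^{2\alpha}(\Omega)\times H^1_0(\Omega)$ satisfying \eqref{bc} and \eqref{en}.

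(b) If $\Omega$ is a flat three-dimensional torus, $f=0$, and $\omega\ge0$ is continuous with $\int\omega=1$, then the same system has a weak solution in $L^{2\alpha}\times H^1$ satisfying \eqref{en}, $\int\omega u=0$ and $\int\omega\rho=M$.
\end{lemma}

Our first result is the compactness of these approximations up to the boundary.

\begin{lemma}\label{Lcomp}
Let $\delta_n\to0$, and let $(\rho_n,u_n)$ be any solutions as in Lemma \ref{Lapp}(a) with $\delta=\delta_n$. Along a subsequence, $u_n\rightharpoonup u$ in $H^1_0(\Omega)$ and
\[
\rho_n\to\rho,\qquad P_{\delta_n}(\rho_n)\to\rho^\gamma,\qquad\rho_nu_n\otimes u_n\to\rho u\otimes u\qquad\text{strongly in }L^1(\Omega).
\]
\end{lemma}

The limit solves the Dirichlet problem in the whole range $\gamma\ge1$.

\begin{theorem}\label{T1}
Let $\gamma\ge1$, let $\Omega$ be a bounded Lipschitz domain in $\R^3$ or $\R^2\times\mathbb T$, and assume \eqref{force}. For every $M>0$ the problem \eqref{NS}, \eqref{bc} has a renormalized weak solution satisfying \eqref{en} and
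\[
u\in H^1_0(\Omega),\qquad\rho^\gamma\in L^{28/27}(\Omega),\qquad\rho|u|^{7/3}\in L^1(\Omega).
\]
\end{theorem}

\begin{remark}
For $\gamma=1$ and $\Omega=\mathbb D\times\mathbb T$, this removes from \cite[Theorem 1.1]{FJ} the axial symmetry, the absence of swirl, the cancellation condition on $g$, and the restriction $f=0$. If the data are invariant under a compact group of isometries of $\Omega$, one obtains an invariant solution by using invariant Galerkin spaces in Subsection \ref{S41}. In particular, axisymmetric data give axisymmetric solutions. For $\gamma>1$, the theorem extends \cite{PW} to Lipschitz domains. We have not optimized the exponents $28/27$ and $7/3$.
\end{remark}

The same estimates apply in unbounded domains.

\begin{theorem}\label{T2}
Let $\gamma=1$, $f=0$, and $g=\dv G$ with $G\in L^2(\X)$.

(i) If $\X=\R^3$, then for every $\rho_\infty>0$ there is a weak solution to \eqref{NS} in $\R^3$ with $u\in L^6(\R^3)$ and
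\begin{equation}\label{far}
\fint_{B_r(0)}|\rho-\rho_\infty|\le Cr^{-1/2}\qquad\text{for all }r\ge1 .
\end{equation}

(ii) If $\X=\R^2\times\mathbb T$, $M>0$, and $0\le\omega\in C_c(\X)$ with $\int\omega=1$, then there is a weak solution to \eqref{NS} in $\X$ with $\int\omega\rho=M$ and $\int\omega u=0$.
\end{theorem}

\begin{remark}
Part (ii) covers every $g\in L^2$ with zero axial mean, since such a $g$ is the axial derivative of an $L^2$ field. However, our weight has compact support and (ii) makes no assertion at infinity. It therefore complements \cite[Theorem 1.2]{FJ} and does not contain it. The normalization of $u$ is the one used by Guillod--Wittwer \cite{GW} for planar incompressible flows.
\end{remark}

The proof has three main points, all concerning the non-negative tensor $T=\rho u\otimes u+PI$.

\textit{1. Interior concentration.} If a test field has a non-negative gradient, the convective term has a good sign. Serre \cite{Se} used the Monge--Amp\`ere equation to produce such fields. The viscous term requires in addition an $L^2$ bound on the gradient, which Hong--Peng--Zhu \cite{HPZ} obtained by capping the Hessian through barycentric transport. Lemma \ref{LMA} is a version of their field, with a different proof. Combined with the potential argument of \cite{JZ}, it controls $\rho|u|^{10/3}$.

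\textit{2. A doubling inequality.} We show that, up to the viscous stress, the integral of $T$ over a ball is bounded by the integral of the pressure over a \emph{smaller} ball. If the scaled $H^1$ norm of $u$ is small, the kinetic part is a small fraction of this bound.

\textit{3. The no-slip boundary.} The weighted estimates of \cite{PW} need $\gamma>1$. We replace powers of the distance to $\partial\Omega$ by a superharmonic truncation $w$, which varies only where the scaled norm of $u$ is small. In a half space, the field $we_3-x_3\nabla w$ has divergence $-x_3\Delta w\ge0$ and is constant where $w=1$. Testing with it and using the doubling inequality, we bound $\int|T||\nabla w|$. The interior estimate then applies to $wT$ across the boundary.

Section \ref{S2} collects the tools. Section \ref{S3} contains the a priori estimates, and Section \ref{S4} the proofs of the results stated above.

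\section{Preparations}\label{S2}

We begin with three classical facts, see \cite{DL,NS}.

\begin{lemma}\label{Lcl}
Let $\Omega$ be a bounded Lipschitz domain and $d=\operatorname{dist}(\cdot,\partial\Omega)$.

(a) (Hardy) $\|u/d\|_2\le C\|\nabla u\|_2$ for $u\in H^1_0(\Omega)$. Conversely, if $u\in H^1(\Omega)$ and $u/d\in L^2(\Omega)$, then $u\in H^1_0(\Omega)$.

(b) (Ne\v cas) $\|p-\fint_\Omega p\|_s\le C\|\nabla p\|_{W^{-1,s}}$ for $p\in L^s(\Omega)$, $1<s<\infty$. The same holds on a torus.

(c) (DiPerna--Lions) If $0\le\rho\in L^2_{loc}$, $u\in H^1_{loc}$ and $\dv(\rho u)=\mathcal R\in L^1_{loc}$, then \eqref{ren} holds with right side $b'(\rho)\mathcal R$.
\end{lemma}

Fix a smooth concave function $b_1$ with $b_1(s)=s$ on $[0,1]$ and $b_1=2$ on $[3,\infty)$, and put $b_k(s)=kb_1(s/k)$. If \eqref{ren} holds with $u\in H^1_0(\Omega)$ and $\Omega$ bounded, or on a torus, then
\begin{equation}\label{zero}
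\int_\Omega b_k(\rho)\dv u=0 .
\end{equation}
Indeed, let $\beta$ be continuous, zero near $0$ and constant near $\infty$. Integrating \eqref{ren} with $b(s)=s\int_s^\infty\beta(r)r^{-2}dr$ gives $\int\beta(\rho)\dv u=0$, and $b_k$ is a uniform limit of such functions $\beta$.

The following potential inequality is also well known.

\begin{lemma}\label{Lpot}
For $V\ge0$ and $u\in H^1(B_1)$,
\[
\int_{B_1}V|u|^2\le C\|u\|^2_{H^1(B_1)}\,\sup_{x\in B_1}\int_{B_1}\frac{V(y)}{|x-y|}\,dy .
\]
\end{lemma}
\begin{proof}
Extend $V$ by zero and $u$ to $H^1(\R^3)$, and let $\mathcal A=V^{1/2}(-\Delta)^{-1/2}$. Schur's test with the function $V^{1/2}$ bounds the $L^2$ operator norm of $\mathcal A\mathcal A^*=V^{1/2}(-\Delta)^{-1}V^{1/2}$ by the supremum above. Now apply $\mathcal A$ to $(-\Delta)^{1/2}u$.
\end{proof}

We need the effective viscous flux identity of Lions under low integrability. A bar denotes a weak $L^1$ limit along a subsequence.

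\begin{lemma}\label{Lflux}
Let $\Omega$ be a bounded domain or a torus. Suppose that $u_n\rightharpoonup u$ in $H^1$, and that $\rho_n\ge0$, $\rho_n|u_n|^2$ and $P_n$ are bounded in $L^s$ for some $s>1$. If $(\rho_n,u_n,P_n)$ satisfies \eqref{NS} up to errors tending to zero in $W^{-1,6/5}$, then for every bounded continuous $b$,
\begin{equation}\label{flux}
\ov{Pb(\rho)}-\ov P\;\ov{b(\rho)}=(\mu+\lambda)\big(\ov{b(\rho)\dv u}-\ov{b(\rho)}\dv u\big).
\end{equation}
\end{lemma}
\begin{proof}
Take a small ball $B\Subset\Omega$ and $\chi\in C_c^\infty(B)$. In $\R^3$ define $z_n=\nabla\Delta^{-1}[\one_B(b(\rho_n)-\ov{b(\rho)})]$. Then $z_n\rightharpoonup0$ in $W^{1,q}(B)$ for every $q<\infty$, so $z_n\to0$ uniformly on $B$. Test the momentum equation with $\chi z_n$. Since $\nabla z_n$ is symmetric, integration by parts in the viscous term gives
\[
\int\chi\big(P_n-(\mu+\lambda)\dv u_n\big)\big(b(\rho_n)-\ov{b(\rho)}\big)=-\int\rho_n(u_n\cdot\nabla z_n)\cdot\chi u_n+o(1).
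\]
It remains to show that the last integral tends to zero. This is true if $\chi u_n$ is replaced by a fixed $v\in C_c^\infty(B)$, by the continuity equation tested with $z_n\cdot v$. Let $\pi_k$ be the projection of $\R^3$ onto $\ov{B_k(0)}$, and let $1<s_1<s$ and $1/q=1/s_1-1/s$. The error in the replacement is at most
\[
C\big\|\rho_n|u_n||\chi u_n-v|\big\|_{s_1}\le C|\{|u_n|>k\}|^{1/q}+C\|\chi\pi_k(u_n)-v\|_q .
\]
Its upper limit is arbitrarily small if we take $k$ large and then $v$ close to $\chi\pi_k(u)$ in $L^q$.
\end{proof}

Next we construct the interior test field; compare \cite{HPZ}. We use the following theorem of Caffarelli--Nirenberg--Spruck \cite[Section 7]{CNS}. Let $B$ be a ball and let $H$ be smooth and positive on $\ov B\times\R^3$. If the problem $\det\nabla^2\psi=H(y,\nabla\psi)$, $\psi|_{\partial B}=0$, has a smooth strictly convex subsolution vanishing on $\partial B$, then it has a strictly convex solution in $C^\infty(\ov B)$.

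\begin{lemma}\label{LMA}
For every compact $E\subset B_1$ with $|E|>0$ there is a smooth vector field $v$ on $B_2$ with symmetric gradient such that
\[
0\le\nabla v\le I,\qquad\dv v\ge\tfrac12\ \text{ on }E,\qquad\|v\|_{L^\infty(B_2)}+\|\nabla v\|^2_{L^2(B_1)}\le C|E|^{1/3}.
\]
\end{lemma}
\begin{proof}
Choose $h\in C^\infty(\R^3)$ with $0<h\le1$, $h=1$ on $E$, and $\int h\le2|E|$. For $R>0$ let $\psi$ be a convex solution of
\[
\det\nabla^2\psi=h(y+\nabla\psi)\ \text{ in }B_{2R},\qquad\psi=0\ \text{ on }\partial B_{2R}.
\]
It exists because $(|y|^2-4R^2)/2$ is a subsolution. The map $Y(y)=y+\nabla\psi(y)$ is injective and $\det\nabla Y\ge1$. Hence
\[
|\nabla\psi(B_{2R})|=\int_{B_{2R}}h(Y)\le\int_{B_{2R}}h(Y)\det\nabla Y\le2|E| .
\]
By convexity, $\nabla\psi(B_{2R})$ contains a ball of radius $\|\psi\|_\infty/(4R)$, and $|\nabla\psi|\le\|\psi\|_\infty/R$ on $\ov{B_R}$. Thus $|\nabla\psi|\le C_0|E|^{1/3}$ on $\ov{B_R}$, with $C_0$ independent of $R$.

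Take $R=2+C_0|B_1|^{1/3}$. For $x\in B_2$, the map $y\mapsto x-\nabla\psi(y)$ sends $\ov{B_R}$ to itself, so $B_2\subset Y(\ov{B_R})$ by Brouwer's theorem. Define $v=\nabla\psi\circ Y^{-1}$ on $B_2$. Then $|v|\le C_0|E|^{1/3}$, and
\[
\nabla v(x)=A(I+A)^{-1},\qquad A=\nabla^2\psi(Y^{-1}(x)),\qquad\det A=h(x).
\]
So $0\le\nabla v\le I$. For $x\in E$, the matrix $A$ has an eigenvalue at least $1$, whence $\dv v\ge1/2$. Finally, $\int_{B_1}|\nabla v|^2\le\int_{B_1}\dv v\le4\pi\|v\|_\infty$.
\end{proof}

The last lemma provides the boundary truncation. Let $\mathcal B_r(y)$ denote the balls of the hyperbolic metric $|dy|/y_3$ on $\R^3_+=\{y_3>0\}$. They are also Euclidean balls, and $B_{y_3/8}(y)\subset\mathcal B_1(y)$.

\begin{lemma}\label{Lmaj}
There are absolute constants $C,R_0$ with the following property. For every $0\le e\in L^1(\R^3_+)$ there is a smooth function $\Theta\ge y_3^{3/4}$ on $\R^3_+$ such that
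\begin{gather}
y_3|\nabla\Theta|+y_3^2|\nabla^2\Theta|\le C\Theta,\qquad-\Delta\Theta\ge\frac{3\Theta}{16y_3^2},\label{M1}\\
\frac1{y_3}\int_{B_{y_3/8}(y)}e\le C\Theta(y)^2,\qquad\int_{\R^3_+}\frac{(\Theta-y_3^{3/4})^2}{y_3^2}\le C\int_{\R^3_+}e .\label{M2}
\end{gather}
Moreover, for every $y$ there is $z\in\mathcal B_{R_0}(y)$ such that
\begin{equation}\label{M3}
\Theta\le\Theta(y)/2\quad\text{on }\mathcal B_1(z).
\end{equation}
\end{lemma}
\begin{proof}
With $z^*=(z_1,z_2,-z_3)$, set
\[
h(z)=\Big(\frac1{z_3}\int_{B_{z_3/2}(z)}e\Big)^{1/2},\qquad k(y,z)=\frac{(y_3z_3)^{3/4}}{|y-z^*|^{5/2}},\qquad
\Theta(y)=y_3^{3/4}+\int_{\R^3_+}k(y,z)h(z)\frac{dz}{z_3^2}.
\]
Fubini's theorem gives $\int h^2z_3^{-2}\le C\int e$. The kernel $k$ is symmetric, and
\[
\int_{\R^3_+}k(y,z)z_3^{1/2}\frac{dz}{z_3^2}=Cy_3^{3/4}\int_0^\infty\frac{dz_3}{z_3^{3/4}(y_3+z_3)^{1/2}}=Cy_3^{1/2}.
\]
By Schur's test it is bounded on $L^2(z_3^{-2}dz)$, which gives the second part of \eqref{M2}. For $z\in B_{y_3/8}(y)$ we have $B_{y_3/8}(y)\subset B_{z_3/2}(z)$ and $k(y,z)\ge c/y_3$, which gives the first part.

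Since $|y-z^*|\ge y_3$, we have $|\nabla_y^jk|\le C_jy_3^{-j}k$ for all $j$. Thus $\Theta$, which is finite almost everywhere, is finite everywhere and smooth. A computation shows that
\[
\Delta_yk=-\Big(\frac3{16y_3^2}+\frac{15z_3}{4y_3|y-z^*|^2}\Big)k,
\]
and \eqref{M1} follows.

By \eqref{M1}, $\log\Theta$ is Lipschitz for the hyperbolic metric, and $-\Delta\Theta\ge c\,\Theta(y)/y_3^2$ on $B_{y_3/2}(y)$. So the mean of $\Theta$ over $\partial B_{y_3/2}(y)$ is at most $(1-c')\Theta(y)$ for an absolute $c'>0$, and the same bound holds at some point of this sphere. Repeating this step a fixed number of times, and using the Lipschitz bound once more, we obtain \eqref{M3}.
\end{proof}

\section{A priori estimates}\label{S3}

This section uses only the momentum equation, written as
\begin{equation}\label{mom}
\dv T=\dv S+\rho f,\qquad T=\rho u\otimes u+pI,\qquad0\le\rho\le p .
\end{equation}
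In the applications $S=\mathbb S(u)+G$, but here $S$ is any square integrable matrix field. Our goal is the following estimate.

\begin{lemma}\label{Lmain}
Let \eqref{mom} hold in a bounded Lipschitz domain $\Omega\subset\X$, with $u\in H^1_0(\Omega)$ and $T,S\in L^2(\Omega)$. Put
\[
N=\|u\|_{H^1(\Omega)},\qquad\Lambda_0=\int_\Omega\tr T+(1+N)\|S\|_2 .
\]
There is a constant $C$ depending only on $\Omega$ and $\|f\|_\infty$ such that
\begin{equation}\label{main}
\|p\|_{L^{28/27}(\Omega)}\le C\Lambda_0,\qquad\int_\Omega\rho|u|^{7/3}\le C\Lambda_0N^{11/26}.
\end{equation}
\end{lemma}

The three subsections below correspond to the three points in the introduction.

\subsection{Compactly supported tensors}

\begin{proposition}\label{P1}
Let $0\le\rho\le p$, $u\in H^1(B_1)$ and $T=\rho u\otimes u+pI$. Suppose that $T,F\in L^1(\R^3)$ and $S\in L^2(\R^3)$ vanish outside $B_1$, and that $\dv T=\dv S+F$ in $\R^3$. Then, with $\Lambda=\|S\|_2+\|F\|_1$ and an absolute constant $C$,
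\begin{equation}\label{int}
\|p\|_{7/6}\le C\Lambda,\qquad\int\rho|u|^{10/3}\le C\Lambda\|u\|_{H^1(B_1)}^{22/13}.
\end{equation}
\end{proposition}
\begin{proof}
Every smooth field $v$ on $B_2$ satisfies
\begin{equation}\label{test}
\int T:\nabla v\le\Lambda\big(\|\nabla v\|_{L^2(B_1)}+\|v\|_{L^\infty(B_1)}\big).
\end{equation}
For the field of Lemma \ref{LMA} we have $T:\nabla v\ge p\dv v\ge\frac12p\one_E$. Hence $\int_Ep\le C\Lambda|E|^{1/6}$ for all compact $E\subset B_1$. Taking $E\subset\{p>s\}$ gives $|\{p>s\}|\le(C\Lambda/s)^{6/5}$, which implies the first estimate.

Next take $v=(x-x_0)(r^2+|x-x_0|^2)^{-1/2}$. Then $|v|\le1$, $0\le\nabla v\le|x-x_0|^{-1}I$, and $\nabla v\ge cr^{-1}I$ on $B_r(x_0)$. So \eqref{test} yields
\[
\int_{B_r(x_0)}\rho|u|^2\le C\Lambda r\qquad\text{for all }x_0\text{ and }r .
\]
We now argue as in \cite{JZ}. For $V=(\rho|u|^2)^{32/33}$, H\"older's inequality gives $\int_{B_r(x_0)}V\le C\Lambda^{32/33}r^{35/33}$. Summing over dyadic annuli, we get $\int V(y)|x_0-y|^{-1}dy\le C\Lambda^{32/33}$. By Lemma \ref{Lpot},
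\[
\int V|u|^2\le C\Lambda^{32/33}\|u\|^2_{H^1(B_1)} .
\]
Since $\rho|u|^{10/3}=(V|u|^2)^{11/13}(\rho^{7/6})^{2/13}$ and $\rho\le p$, the second estimate follows from H\"older's inequality.
\end{proof}

\subsection{Estimates away from the boundary}

The point of the next proposition is that the pressure on the right side is integrated over a smaller ball than on the left.

\begin{proposition}\label{P2}
Let \eqref{mom} hold in $B_r$, with $u\in H^1(B_r)$, $T\in L^1(B_r)$, $S\in L^2(B_r)$ and $r\|f\|_\infty\le1$. Put
\[
N_r=\Big(\fint_{B_r}|u|^2+r^2|\nabla u|^2\Big)^{1/2},\qquad H=\fint_{B_{r/4}}p+\Big(\fint_{B_r}|S|^2\Big)^{1/2}.
\]
If $N_r\le N_*$, there is a constant $C$ depending only on $N_*$ such that
\begin{equation}\label{dbl}
\Big(\fint_{B_{r/2}}p^{7/6}\Big)^{6/7}\le CH,\qquad\Big(\fint_{B_{r/2}}(\rho|u|^2)^{35/33}\Big)^{33/35}\le CN_rH .
\end{equation}
\end{proposition}
\begin{proof}
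By translation and dilation we may assume that the ball is $B_1(0)$. Let $\sigma=(1-|x|^2)_+$, let $m\ge64$, and define
\[
A_1=\int\sigma^{m-1}\big(\rho(u\cdot x)^2+p\big),\qquad A_2=\int\sigma^m\rho|u|^2 .
\]
Until $m$ is fixed, $C$ denotes absolute constants and $C_m$ constants depending on $m$.

The field $\sigma^mx$ is a $C^1$ limit of test fields in $B_1$. Testing \eqref{mom} with it gives
\[
2m\int\sigma^{m-1}\big(\rho(u\cdot x)^2+p|x|^2\big)\le A_2+4\int\sigma^mp+C_m\|S\|_2 .
\]
The left side is at least $\frac m8(A_1-\int_{B_{1/4}}p)$, and $\int\sigma^mp\le A_1$. Therefore
\begin{equation}\label{A1}
A_1\le16W/m,\qquad\text{where }W=A_2+C_mH .
\end{equation}

Let $\chi=\sigma^{m+1/2}$. In $\R^3$ we have
\begin{equation}\label{loc}
\dv(\chi T)=\dv(\chi S)+F,\qquad F=(T-S)\nabla\chi+\chi\rho f .
\end{equation}
Because $\nabla\chi$ is radial, $|T\nabla\chi|\le(2m+1)\sigma^{m-1/2}(\rho|u||u\cdot x|+p)$. After enlarging the constant $C_m$ in $W$, we obtain
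\[
\|\chi S\|_2+\|F\|_1\le Cm\big(\sqrt{A_1A_2}+A_1\big)+C_m\|S\|_2\le C\sqrt m\,W .
\]
Proposition \ref{P1}, applied to $\chi\rho$ and $\chi p$, gives
\begin{equation}\label{chi}
\|\chi p\|_{7/6}\le C\sqrt m\,W,\qquad\int\chi\rho|u|^{10/3}\le C\sqrt m\,WN_1^{22/13}.
\end{equation}
Since $\frac35(m+\frac12)+\frac25(m-1)\le m$ and $\sigma\le1$, H\"older's inequality, \eqref{A1} and \eqref{chi} imply
\[
A_2\le\Big(\int\chi\rho|u|^{10/3}\Big)^{3/5}\Big(\int\sigma^{m-1}\rho\Big)^{2/5}\le Cm^{-1/10}N_*^{66/65}\,W .
\]
Fix $m=m(N_*)$ so that the right side is at most $W/2$. Then $W\le2C_mH$. Now \eqref{dbl} follows from \eqref{chi} and from the inequality $\|\rho|u|^2\|_{35/33}\le\|\rho|u|^{10/3}\|_1^{3/5}\|\rho\|_{7/6}^{2/5}$ on $B_{1/2}$.
\end{proof}

\subsection{Estimates near the boundary}

Assume the hypotheses of Lemma \ref{Lmain}. Around a given boundary point choose orthonormal coordinates $x=(x',x_3)$, a radius $R\le1/4$, and a Lipschitz function $\ell:\R^2\to\R$ with $\ell(0)=0$, such that
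\[
\Omega\cap B_R=\{x_3>\ell(x')\}\cap B_R .
\]
Fix $\zeta\in C_c^\infty(B_{R/2})$ with $0\le\zeta\le1$.

\begin{proposition}\label{P3}
There is a function $0<w\le1$ on $\Omega\cap B_R$ such that $\zeta w\in H^1_0(\Omega)$ and
\begin{equation}\label{bdry}
\|\nabla(\zeta w)\|_2\le C(1+N),\qquad\int_\Omega\zeta\,\big(|\nabla w|+w^{-1/3}\big)\tr T\le C\Lambda_0 .
\end{equation}
The constant $C$ depends only on $\Omega$, the chart, $\zeta$ and $\|f\|_\infty$.
\end{proposition}
\begin{proof}
\textit{Step 1. Construction of the truncation.}

We use the regularized flattening of Ne\v cas and Dahlberg--Kenig--Stein. With a standard mollifier $\phi$ supported in the unit disc, let
\[
\Phi(y)=\Big(y',\ (1+\|\nabla\ell\|_\infty)y_3+\int_{\R^2}\ell(y'-y_3\xi)\phi(\xi)\,d\xi\Big).
\]
This is a smooth bi-Lipschitz map from $\R^3_+$ onto $\{x_3>\ell(x')\}$. Its Jacobian $J$ and its derivatives satisfy
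\begin{equation}\label{Phi}
\partial_3\Phi=Je_3,\qquad1\le J\le C,\qquad|\nabla^2\Phi|\le C/y_3 .
\end{equation}
We regard functions of $y$ as functions of $x=\Phi(y)$, and write $t=y_3$. On $\Omega\cap B_{3R/4}$, the function $t$ is comparable to $d=\operatorname{dist}(\cdot,\partial\Omega)$.

Apply Lemma \ref{Lmaj} to $e=(|\nabla_xu|^2+|u|^2/d^2)\one_{\Omega\cap B_R}$. By Hardy's inequality, $\int e\le CN^2$. For a small number $\eta\in(0,1)$ define
\[
\theta=\Theta/\eta,\qquad w=1-(1-\theta)_+^3,\qquad Z=\{\theta<1\}\cap\Omega\cap\operatorname{supp}\zeta .
\]
The constants below are independent of $\eta$ until it is fixed at the end of Step 3. From \eqref{M1} and \eqref{M2} we get
\begin{gather}
\|\theta/t\|_{L^2(\Omega\cap B_R)}\le C(1+N)/\eta,\label{w1}\\
\min\{\theta,1\}\le w\le\min\{3\theta,1\},\qquad t|\nabla_yw|+t^2|\nabla_y^2w|\le C\theta\one_{\{\theta<1\}},\label{w2}\\
-\Delta_yw=-3(1-\theta)_+^2\Delta_y\theta+6(1-\theta)_+|\nabla_y\theta|^2\ge c\,\theta t^{-2}\one_{\{\theta<1/2\}} .\label{w3}
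\end{gather}
We shall compare the two integrals
\[
I_1=\int_Z\zeta\,\frac\theta t\Big(p+\frac{\rho|u|^2}\eta\Big)dx,\qquad I_0=\int_{Z\cap\{\theta<1/2\}}\zeta\,\frac\theta t\,p\,dx .
\]
They are finite by \eqref{w1}, since $T\in L^2$.

\textit{Step 2. Application of the doubling inequality.}

For $x=\Phi(y)\in Z$ put $Q(x)=\Phi(\mathcal B_1(y))$ and $Q^*(x)=\Phi(\mathcal B_{R_0+2}(y))$. On $Q^*(x)$, the functions $t$ and $\theta$ are comparable to their values at $x$. The diameter and volume of $Q^*(x)$ are comparable to $t(x)$ and $t(x)^3$. Since $t(x)^{3/4}\le\Theta(x)<\eta$, we have $Q^*(x)\subset\Omega\cap B_{3R/4}$ for small $\eta$. We claim that
\begin{equation}\label{chain}
\int_{Q(x)}\Big(p+\frac{\rho|u|^2}\eta\Big)\le C\int_{Q^*(x)\cap\{\theta<1/2\}}p+Ct(x)^{3/2}\|S\|_{L^2(Q^*(x))} .
\end{equation}

Let $r=c\,t(x)$, with $c$ so small that for every $\xi=\Phi(\hat y)$ with $\hat y\in\mathcal B_{R_0+1}(y)$,
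\[
B_r(\xi)\subset\Phi\big(B_{\hat y_3/8}(\hat y)\big)\subset Q^*(x).
\]
On such a ball $d\le Cr$, so \eqref{M2} gives $N_r\le C\Theta(\hat y)\le C\eta$. For small $\eta$ we have $N_r\le1$ and $r\|f\|_\infty\le1$. Proposition \ref{P2} then yields
\begin{equation}\label{step}
\int_{B_{r/2}(\xi)}\Big(p+\frac{\rho|u|^2}\eta\Big)\le C\int_{B_{r/4}(\xi)}p+Ct(x)^{3/2}\|S\|_{L^2(Q^*(x))} .
\end{equation}
Let $z$ be the point in \eqref{M3}. Any $\xi_0\in Q(x)$ is joined to $\Phi(z)$ by a bounded number of points $\xi_i\in\Phi(\mathcal B_{R_0+1}(y))$ with $|\xi_i-\xi_{i+1}|\le r/4$. As $B_{r/4}(\xi_i)\subset B_{r/2}(\xi_{i+1})$, we can iterate \eqref{step} along this chain. The last ball lies in $\Phi(\mathcal B_1(z))$, where $\theta<1/2$. Covering $Q(x)$ by a bounded number of balls $B_{r/2}(\xi_0)$ proves \eqref{chain}.

Choose points $x_j\in Z$ whose preimages form a maximal $1$-separated subset of $\Phi^{-1}(Z)$ in the hyperbolic metric. The sets $Q(x_j)$ cover $Z$, and the sets $Q^*(x_j)$ have bounded overlap. Put $a_j=(\theta/t)(x_j)\sup_{Q(x_j)}\zeta$. Since $\zeta$ is Lipschitz and $\theta(x_j)<1$,
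\[
a_j\le C(\zeta\theta/t+1)\ \text{ on }Q^*(x_j),\qquad a_jt(x_j)^{3/2}\le C\|\theta/t\|_{L^2(Q^*(x_j))} .
\]
Multiply \eqref{chain} at $x_j$ by $a_j$ and sum over $j$. The Cauchy--Schwarz inequality and \eqref{w1} give
\begin{equation}\label{I1}
I_1\le CI_0+C\Lambda_0/\eta .
\end{equation}

\textit{Step 3. The test field.}

Let $\varphi$ be the Piola transform of $we_3-y_3\nabla_yw$. By \eqref{Phi},
\[
\varphi=J^{-1}\nabla\Phi\,(we_3-t\nabla_yw)=we_3-J^{-1}t\,\nabla\Phi\,\nabla_yw .
\]
The Piola identity and \eqref{w3} give
\[
\dv_x\varphi=J^{-1}\dv_y(we_3-y_3\nabla_yw)=-J^{-1}t\,\Delta_yw\ge c\,\frac\theta t\one_{\{\theta<1/2\}} .
\]
By \eqref{Phi} and \eqref{w2},
\[
|\varphi|\le C\min\{\theta,1\},\qquad|\nabla_x\varphi|+|\nabla_xw|\le C\,\frac\theta t\one_{\{\theta<1\}} .
\]
Thus $\zeta\varphi$ and $\zeta w$ lie in $H^1_0(\Omega)$, with norms at most $C(1+N)/\eta$, by \eqref{w1} and Lemma \ref{Lcl}(a). Since $T\in L^2$, we may test \eqref{mom} with $\zeta\varphi$:
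\[
\int\zeta p\dv\varphi=-\int\zeta\rho u\otimes u:\nabla\varphi-\int\varphi\cdot T\nabla\zeta+\int S:\nabla(\zeta\varphi)-\int\zeta\rho f\cdot\varphi .
\]
The left side is at least $cI_0$. The first term on the right is at most $C\eta I_1$, and the others are at most $C\Lambda_0/\eta$. Together with \eqref{I1}, this gives
\[
I_1\le C\eta I_1+C\Lambda_0/\eta .
\]
We now fix $\eta$ small, depending only on $\Omega$, the chart, $\zeta$ and $\|f\|_\infty$, and conclude that $I_1\le C\Lambda_0$.

On $Z$ we have $w\ge\theta\ge t^{3/4}$, and hence $w^{-1/3}\le\theta^{-1/3}\le\theta/t$. Where $\theta\ge1$, we have $w=1$ and $\nabla w=0$. So the bound on $I_1$ proves \eqref{bdry}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmain}]
Take a finite smooth partition of unity on $\ov\Omega$ such that each member $\zeta$ is either as in Proposition \ref{P3} or supported in a small interior ball. In the second case \eqref{bdry} holds with $w=1$.

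Let $\chi=\zeta w$, extended by zero from its chart to $\R^3$. The product of $\chi$ with any smooth field lies in $H^1_0(\Omega)$, so \eqref{loc} holds in all of $\R^3$. By \eqref{bdry}, $\|\chi S\|_2+\|F\|_1\le C\Lambda_0$. Extend $u$ by zero, and lift it to $\R^3$ if $\X=\R^2\times\mathbb T$. Proposition \ref{P1} gives
\[
\|\zeta wp\|_{7/6}\le C\Lambda_0,\qquad\int\zeta w\rho|u|^{10/3}\le C\Lambda_0N^{22/13}.
\]
We remove $w$ by H\"older's inequality and \eqref{bdry}:
\begin{align*}
\int(\zeta p)^{28/27}&\le\Big(\int(\zeta wp)^{7/6}\Big)^{2/9}\Big(\int\zeta w^{-1/3}p\Big)^{7/9}\le C\Lambda_0^{28/27},\\
\int\zeta\rho|u|^{7/3}&\le\Big(\int\zeta w\rho|u|^{10/3}\Big)^{1/4}\Big(\int\zeta w^{-1/3}\rho|u|^2\Big)^{3/4}\le C\Lambda_0N^{11/26}.
\end{align*}
Summing over the partition proves \eqref{main}.
\end{proof}

\section{Construction of weak solutions}\label{S4}

\subsection{Approximate solutions--the proof of Lemma \ref{Lapp}}\label{S41}

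Here $\delta$ is fixed and constants may depend on it. Steps 1--3 prove part (a).

\textit{Step 1. Elliptic regularization.}

Let $0<\kappa\le1$ and $\rho_*=M/|\Omega|$. For $u\in C_c^\infty(\Omega)$ consider the linear problem
\begin{equation}\label{ell}
\kappa\int_\Omega\big(\nabla\rho\cdot\nabla\phi+(\rho-\rho_*)\phi\big)=\int_\Omega\rho u\cdot\nabla\phi\qquad\forall\phi\in H^1(\Omega).
\end{equation}
Testing with $\min\{\rho_-/\epsilon,1\}$ and letting $\epsilon\to0$ shows that $H^1$ solutions are non-negative whenever $\rho_*\ge0$. In particular, the homogeneous problem has only the zero solution. By the Fredholm alternative there is a unique solution $\rho=\rho[u]$, continuous in $u\in L^\infty$. It has mass $M$, and Moser iteration bounds $\|\rho\|_\infty$ in terms of $\kappa$ and $\|u\|_\infty$. Testing with $(\rho+\epsilon)^{q-1}$, or with $\log(\rho+\epsilon)$ if $q=1$, and letting $\epsilon\to0$ gives
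\begin{equation}\label{sign}
-\int\rho^q\dv u\ge\frac{4\kappa}q\|\nabla\rho^{q/2}\|_2^2\qquad(q\ge1).
\end{equation}

In a finite-dimensional space of smooth compactly supported fields, we seek $u$ such that, with $\rho=\rho[u]$ and for all $\varphi$ in that space,
\begin{equation}\label{gal}
\int(\mathbb S(u)+G):\nabla\varphi+\frac12\int\rho\big[(u\cdot\nabla u)\cdot\varphi-(u\cdot\nabla\varphi)\cdot u\big]-\int P_\delta(\rho)\dv\varphi-\int\rho f\cdot\varphi=0 .
\end{equation}
For $\varphi=u$ the convective term vanishes. By \eqref{sign}, the mass constraint and Sobolev's inequality, the left side is then at least
\[
c_\kappa\big(\|u\|_{H^1}^2+\|\rho\|_{H^1}^2+\|\rho\|_{3\alpha}^\alpha\big)-C_\kappa .
\]
Brouwer's theorem gives a solution, with bounds independent of the dimension. As the spaces exhaust $H^1_0(\Omega)$, a subsequence of the densities converges strongly in $L^{2\alpha}$. The limit $(\rho_\kappa,u_\kappa)$ satisfies \eqref{ell}, and \eqref{gal} for all $\varphi\in H^1_0(\Omega)$. It also satisfies $\int\rho_\kappa\dv u_\kappa\le0$, and \eqref{en} with $2\kappa\delta\|\nabla\rho_\kappa\|_2^2$ added to the left side.

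\textit{Step 2. Bounds independent of $\kappa$.}

The energy inequality gives $\|u_\kappa\|_{H^1}\le C(1+\|\rho_\kappa\|_6)$. Write $P=P_\delta(\rho_\kappa)$. By \eqref{gal}, Lemma \ref{Lcl}(b) and the bound $|\{\rho_\kappa>k\}|\le M/k$,
\begin{equation}\label{nec}
\|P\|_2\le C\Big(\int P+1+\|\rho_\kappa\|_6^3\Big)\le C(k)+Ck^{-1/2}\|P\|_2+C\|P\|_2^{3/\alpha}.
\end{equation}
Taking $k$ large, we obtain $\|\rho_\kappa\|_{2\alpha}+\|u_\kappa\|_{H^1}+\sqrt\kappa\|\nabla\rho_\kappa\|_2\le C$.

\textit{Step 3. The limit $\kappa\to0$.}

The convective term in \eqref{gal} differs from $-\int\rho u\otimes u:\nabla\varphi$ by $\frac12\int\rho u\cdot\nabla(u\cdot\varphi)$. By \eqref{ell}, this difference is $O(\sqrt\kappa)\|\varphi\|_{W^{1,6}}$, and $\dv(\rho_\kappa u_\kappa)\to0$ in $H^{-1}$. So Lemma \ref{Lflux} applies. The $L^{2\alpha}$ bound allows us to take $b=b_k$ in \eqref{flux} and let $k\to\infty$.

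The weak limit $(\rho,u)$ satisfies the continuity equation in $\X$. It is renormalized by Lemma \ref{Lcl}(c), and \eqref{zero} gives $\int\rho\dv u=0$. Therefore
\[
\int\big(\ov{P_\delta(\rho)\rho}-\ov{P_\delta(\rho)}\,\rho\big)=(\mu+\lambda)\lim\int\rho_\kappa\dv u_\kappa\le0 .
\]
Since $P_\delta$ is strictly increasing, $\rho_\kappa\to\rho$ in measure. Passing to the limit proves (a).

\textit{Step 4. The torus.}

Replace $H^1_0$ by $\{u\in H^1:\int\omega u=0\}$. For $L>0$, replace $\rho[u]$ by $\tau\rho[u]$, where $\tau=\min\{L,M/\int\omega\rho[u]\}$. This density depends continuously on $u$ and solves \eqref{ell} with $\tau\rho_*$ in place of $\rho_*$. Step 1 gives a solution with $\int\rho_\kappa\le LM$ and $\int\omega\rho_\kappa\le M$, and at least one of these is an equality.

Estimate \eqref{nec} remains valid with $\int\omega P$ in place of $\int P$, and then uses only $\int\omega\rho_\kappa\le M$. So $\|\rho_\kappa\|_{2\alpha}$ is bounded independently of $L$ and $\kappa$. For large $L$ it follows that $\int\omega\rho_\kappa=M$. Since $f=0$, the weak form of \eqref{NS} is unchanged when a constant is added to the test field. Hence Step 3 applies and proves (b).\qed

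\subsection{Compactness in bounded domains--the proof of Theorem \ref{T1}}\label{S42}

We prove Lemma \ref{Lcomp} and Theorem \ref{T1} together.

\textit{Step 1. Closing the estimates.}

A solution from Lemma \ref{Lapp}(a) satisfies the hypotheses of Lemma \ref{Lmain} with $p=1+P_\delta(\rho)$ and $S=\mathbb S(u)+G$. Constants are now independent of $\delta$. Let $K=\int\rho|u|^2$. By \eqref{en} and $\int\rho|u|\le(MK)^{1/2}$,
\[
N\le C(1+K)^{1/4},\qquad\Lambda_0\le3\int p+C(1+K).
\]
Splitting $\Omega$ at the level $\rho=k$ and using \eqref{main}, we get
\[
\int p\le C(k)+(M/k)^{1/28}\|p\|_{28/27}\le C(k)+Ck^{-1/28}\Lambda_0 .
\]
For large $k$ this gives $\Lambda_0\le C(1+K)$. Using \eqref{main} again,
\[
K^{7/6}\le M^{1/6}\int\rho|u|^{7/3}\le C(1+K)^{1+11/104}.
\]
Since $11/104<1/6$, $K$ is bounded. With H\"older's inequality we conclude that
\begin{equation}\label{unif}
\|u\|_{H^1}+\|P_\delta(\rho)\|_{28/27}+\int_\Omega\rho|u|^{7/3}+\big\|\rho|u|^2\big\|_{196/195}\le C .
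\end{equation}

\textit{Step 2. The weak limit.}

Along a subsequence, $\rho_n\rightharpoonup\rho$ in $L^{28/27}$, and $u_n\to u$ weakly in $H^1_0$ and almost everywhere. By \eqref{unif} and Egorov's theorem, $\rho_nu_n\rightharpoonup\rho u$ and $\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u$ in $L^1(\Omega)$. The artificial pressure tends to zero in $L^1$, because for every $k$
\[
\delta_n\int(\rho_n^2+\rho_n^\alpha)\le\delta_nC(k)+Ck^{-1/28}.
\]
Thus $(\rho,u)$ satisfies \eqref{bc}, \eqref{en}, the continuity equation in $\X$, and the momentum equation with pressure $\ov{\rho^\gamma}$. For $\gamma=1$ it is already a weak solution.

\textit{Step 3. Renormalization.}

We follow the truncation method of \cite{FNP}, with the variance argument of \cite{Yu} to include $\gamma=1$. Let $\nu_x$ be the Young measure of $\rho_n$, and write $\ov{b_k}=\ov{b_k(\rho)}$. Define
\begin{align*}
\Gamma_k&=\ov{\rho^\gamma b_k(\rho)}-\ov{\rho^\gamma}\;\ov{b_k}=\frac12\iint(s^\gamma-r^\gamma)(b_k(s)-b_k(r))\,d\nu_x(s)\,d\nu_x(r),\\
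V_k&=\int|b_k(s)-\ov{b_k}|^2d\nu_x(s)=\frac12\iint|b_k(s)-b_k(r)|^2\,d\nu_x(s)\,d\nu_x(r).
\end{align*}
The function $b_k$ is non-decreasing and $1$-Lipschitz, and $|s^\gamma-r^\gamma|\ge|s-r|^\gamma$. Hence $V_k\le\Gamma_k+1$. By Lemma \ref{Lflux},
\begin{equation}\label{Gam}
\int\Gamma_k=(\mu+\lambda)\lim_{n\to\infty}\int\big(b_k(\rho_n)-\ov{b_k}\big)\dv u_n\le C\Big(\int V_k\Big)^{1/2}.
\end{equation}
So $\int V_k\le C$. By Fatou's lemma, the variance $V(x)=\int|s-\rho(x)|^2d\nu_x(s)$ belongs to $L^1(\Omega)$. Note also that $V_k\le V$.

Put $\beta_k(s)=b_k(s)-sb_k'(s)$, so that $0\le\beta_k\le b_k\one_{\{s>k\}}$. Passing to the limit in \eqref{ren} gives
\[
\dv(\ov{b_k}\,u)=\mathcal R_k:=\ov{\beta_k(\rho)\dv u}\quad\text{in }\mathcal D'(\X).
\]
Let $b\in C^1$ with $\operatorname{supp}b'\subset[0,L]$. By Lemma \ref{Lcl}(c), $\ov{b_k}$ satisfies \eqref{ren} with right side $b'(\ov{b_k})\mathcal R_k$, and
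\[
\|b'(\ov{b_k})\mathcal R_k\|_1^2\le C\int_{\Omega\cap\{\ov{b_k}\le L\}}\int\beta_k^2\,d\nu_x\,dx .
\]
If $k\ge2L$ and $\ov{b_k}\le L$, then $\beta_k(s)\le2|b_k(s)-\ov{b_k}|$, so the inner integral is at most $4V$. It is also at most $\int_{s>k}s^2d\nu_x$, which tends to zero almost everywhere. By dominated convergence, $b'(\ov{b_k})\mathcal R_k\to0$ in $L^1$. Since $\ov{b_k}\to\rho$ almost everywhere, $\rho$ satisfies \eqref{ren}.

\textit{Step 4. Strong convergence.}

Now \eqref{zero} holds for both $(\rho_n,u_n)$ and $(\rho,u)$. So the identity in \eqref{Gam} becomes
\[
\int\Gamma_k=(\mu+\lambda)\int\big(b_k(\rho)-\ov{b_k}\big)\dv u .
\]
The difference $b_k(\rho)-\ov{b_k}$ is bounded by $V^{1/2}\in L^2$ and tends to zero almost everywhere. Therefore $\int\Gamma_k\to0$. By Fatou's lemma, $\iint(s^\gamma-r^\gamma)(s-r)\,d\nu_x\,d\nu_x=0$ for almost every $x$, so $\nu_x$ is a Dirac mass. Thus $\rho_n\to\rho$ in measure. With \eqref{unif}, this gives the convergences in Lemma \ref{Lcomp}, the identity $\ov{\rho^\gamma}=\rho^\gamma$, and the integrability stated in Theorem \ref{T1}.\qed

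\subsection{Unbounded domains--the proof of Theorem \ref{T2}}

Since $\gamma=1$, we may take $p=P_\delta(\rho)$ or $p=\rho$ in \eqref{mom}.

\textit{Proof of (i).} All balls are centred at the origin. Let $(\rho_n,u_n)$ be the solution constructed in Subsection \ref{S42} on $B_n$, with mass $\rho_\infty|B_n|$. By \eqref{en},
\[
\|\nabla u_n\|_2+\|u_n\|_6+\|\mathbb S(u_n)+G\|_2\le C,
\]
and the same bound holds for its approximations. Put $m_n(r)=\fint_{B_r}\rho_n$ and $K_n=\fint_{B_n}\rho_n|u_n|^2$.

Dilate $B_n$ to $B_1$ and write $\tilde\rho_n(x)=\rho_n(nx)$. After dilation, $N\le Cn^{-1/2}$ and $\|S\|_2\le Cn^{-3/2}$. Apply Lemma \ref{Lmain} on $B_1$ to the dilated approximations and let $\delta\to0$. This gives
\[
\|\tilde\rho_n\|_{28/27}\le C(1+K_n),\qquad K_n^{7/6}\le C(1+K_n)n^{-11/52}.
\]
So $K_n\to0$, and the momentum equation shows that $\nabla\tilde\rho_n\to0$ in $\mathcal D'(B_1)$. As $\tilde\rho_n$ has mean $\rho_\infty$, it converges to $\rho_\infty$ weakly in $L^{28/27}(B_1)$. In particular, $m_n(n/2)\to\rho_\infty$.

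For $1\le r\le n/2$, apply Proposition \ref{P2} on $B_{2r}$, where $N_{2r}\le Cr^{-1/2}$. Then use Lemma \ref{Lcl}(b) on $B_r$ with $s=35/33$. We obtain
\[
\fint_{B_r}|\rho_n-m_n(r)|\le Cr^{-1/2}\big(1+m_n(r)\big).
\]
The same bound follows for $|m_n(r')-m_n(r)|$ when $r/2\le r'\le r$. We iterate it downwards from $r=n/2$. Since $r^{-1/2}$ is summable over dyadic radii $r\ge1$, we get $m_n(r)\le C$, and then
\[
\fint_{B_r}|\rho_n-m_n(n/2)|\le Cr^{-1/2}\qquad(1\le r\le n/2).
\]
By \eqref{dbl}, $\rho_n$ and $\rho_n|u_n|^2$ are bounded in $L^{35/33}_{loc}(\R^3)$. As in Step 2 of Subsection \ref{S42}, a subsequence converges weakly to a weak solution in $\R^3$. Lower semicontinuity gives \eqref{far}.

\textit{Proof of (ii).} Apply Lemma \ref{Lapp}(b) on $(\R/2n\mathbb Z)^2\times\mathbb T$ for large $n$, with $\delta=1/n$ and with $G$ restricted to $(-n,n)^2\times\mathbb T$. By \eqref{en}, $\|\nabla u_n\|_2\le C$. Since $\int\omega u_n=0$, the sequence $u_n$ is bounded in $H^1_{loc}(\X)$.

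Let $p_n=P_{1/n}(\rho_n)$, and choose a ball $B_r$ with $r<1/2$ on which $\omega\ge c>0$. Then $\int_{B_r}\rho_n\le M/c$, and Proposition \ref{P2} gives
\[
\|p_n\|_{L^{7/6}(B_{r/2})}\le C+C\int_{B_{r/4}}p_n\le C(k)+Ck^{-1/7}\|p_n\|_{L^{7/6}(B_{r/2})} .
\]
Taking $k$ large bounds the left side. Applying \eqref{dbl} along chains of balls, we find that $p_n$ and $\rho_n|u_n|^2$ are bounded in $L^{35/33}_{loc}(\X)$. Step 2 of Subsection \ref{S42} again produces a weak solution. The two normalizations pass to the limit because $\omega$ has compact support.\qed

\end{document}
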